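\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{set}[thm]{Setting}
\numberwithin{equation}{section}

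\begin{document}

\title[A Bochner principle for hyperbolic birational maps]{A Bochner principle for
hyperbolic birational maps and its applications to invariant geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all meromorphic geometric structures preserved by a cohomologically
hyperbolic birational self-map $f$ of a non-uniruled complex projective manifold.
Equivalently, we compute the Galois groupoid of $f$, up to a finite cover and an
iterate. The main step is a Bochner principle: on a suitable model, the invariant
subsheaves of tensor bundles are parallel for a singular Ricci-flat metric. It follows
that $f$ preserves a rigid structure if and only if it is a Kummer example, and that a
primitive $f$ preserves a foliation if and only if it is a Kummer example. For
non-uniruled varieties, this extends to all dimensions a theorem of Cantat and Favre on
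surfaces. The same conclusions hold for every birational self-map of a projective
hyperk\"ahler manifold with first dynamical degree greater than one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A birational self-map $f$ of a complex projective variety is called a \emph{Kummer
example} if it is birationally conjugate to an automorphism of a finite quotient $A/F$
of an abelian variety, induced by an affine automorphism of $A$. Such a map preserves a
flat meromorphic connection. If its first dynamical degree $\lambda_1(f)$ is greater
than one, it also preserves a stable and an unstable foliation. Cantat and Favre
\cite{CF} proved a converse for surfaces: on a non-uniruled surface, a birational map
with $\lambda_1(f)>1$ that preserves a foliation is a Kummer example.

In higher dimension, the problem is to find all the meromorphic geometric structures
(foliations, webs, tensors, connections, and so on) that such a map can preserve. For
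rigid structures, this is a birational form of the classification problem of D'Ambra
and Gromov \cite{DG}. For arbitrary structures, it amounts to computing the Galois
groupoid of $f$ in the sense of Malgrange \cite{Ma}. That computation was done by
Casale for rational maps of $\mathbb P^1$ \cite{Cas}, and by Cantat and Loray for
mapping class group actions on cubic surfaces \cite{CL}.

The results known to us in dimension at least three concern special structures. Cantat
classified the Anosov automorphisms of projective manifolds whose stable and unstable
foliations are holomorphic \cite{Ca}. Lo Bianco proved that a birational map of a
hyperk\"ahler manifold with $\lambda_1(f)>1$ preserves no fibration \cite{LB1}, and he
began the study of its invariant foliations \cite{LB2}. Symmetries of transversely
projective foliations of codimension one are treated in \cite{LPRT}. Kummer examples
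have also been characterized by their measure of maximal entropy \cite{CD,FT,Ja} and by
the presence of many commuting automorphisms \cite{Zh}. To our knowledge, invariant
foliations had not been classified even for automorphisms of hyperk\"ahler manifolds.

This paper solves the problem for hyperbolic maps of non-uniruled varieties. The method
comes from the work of Biswas, Dumitrescu and Guenancia \cite{BDG}, which builds on
\cite{Du,Gue}. They study \emph{holomorphic} geometric structures by means of a singular
Ricci-flat metric in a nef and big class $\alpha$. Bochner's argument survives the
singularities because its error terms are intersection numbers of $\alpha^{n-1}$ with
exceptional divisors, and these vanish. We shall see that the dynamics provides a class
$\alpha$ for which the poles of all invariant \emph{meromorphic} structures are
negligible in the same sense.

Let $X$ be a complex projective manifold of dimension $n\ge 2$ and $f$ a birational
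self-map of $X$. We assume that
\begin{itemize}
\item $X$ is not uniruled, and
\item $f$ is numerically hyperbolic (Definition~\ref{def-hyp}).
\end{itemize}
The second condition holds whenever $f$ is \emph{cohomologically hyperbolic}, meaning
that one of its dynamical degrees is larger than all the others
(Proposition~\ref{cohom}). It also holds whenever $X$ is an irreducible hyperk\"ahler
manifold and $\lambda_1(f)>1$ (Corollary~\ref{hk}).

Our first result is the following Bochner principle (see Proposition~\ref{cover} and
Corollary~\ref{parallel}).

\begin{bigthm}\label{thmA}
Under the above assumptions, $X$ is birational to a variety $Y$ with canonical
singularities which has a finite cover, \'etale in codimension one,
$$Z\,=\,A\times Z_1\times\cdots\times Z_r\,\longrightarrow\, Y$$
with the following properties.
\begin{enumerate}
\item $A$ is an abelian variety, and each $Z_i$ is an irreducible Calabi--Yau variety
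with volume form $\sigma_i$ or an irreducible symplectic variety with symplectic form
$\sigma_i$.
\item An iterate of $f$ lifts to a birational map $g=g_0\times\cdots\times g_r$ of $Z$
which is an isomorphism in codimension one. The map $g_0$ is affine,
$g_i^*\sigma_i=\sigma_i$ for $i\ge 1$, and no nonzero effective divisor is
$g$-invariant.
\item There is a Ricci-flat K\"ahler metric on $Z_\reg$ for which every $g$-invariant
saturated subsheaf of a tensor bundle is a parallel subbundle.
\end{enumerate}
\end{bigthm}

The product decomposition is that of \cite{Dr2,GGK,HP}, and the analysis behind (3) is
that of \cite{Gue,GGK,BDG}. The new point is that hyperbolicity yields a model $Y$ with
no invariant pseudoeffective class. This needs neither an eigenclass of $f$ nor any case
of the abundance conjecture beyond numerical dimension zero. For automorphisms having
nef eigenclasses with a big sum, similar contractions appear in \cite{Zh,Ja}.

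Let $\cG$ be the pseudogroup of local biholomorphisms $\psi_0\times\cdots\times\psi_r$
of $Z_\reg$ such that $\psi_i^*\sigma_i=\sigma_i$ for $i\ge1$, and $\psi_0$ is affine
with linear part in the Zariski closure of the group generated by $dg_0$. The next
result says that $\cG$ is the Galois groupoid of $g$ (see Theorem~\ref{galois}).

\begin{bigthm}\label{thmB}
In the situation of Theorem~\ref{thmA}, a meromorphic geometric structure on $Z$, of any
order and any type, is preserved by $g$ if and only if it is preserved by $\cG$. Such a
structure is holomorphic on $Z_\reg$.
\end{bigthm}

We call $f$ \emph{primitive} if no iterate of $f$ preserves a rational fibration
$X\dashrightarrow B$ with $0<\dim B<n$. On a surface, every map with $\lambda_1(f)>1$ is
primitive and cohomologically hyperbolic. Part (3) below therefore extends the theorem
of Cantat and Favre quoted above (see Theorem~\ref{kummer}).

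\begin{bigthm}\label{thmC}
In the situation of Theorem~\ref{thmA}, the following hold.
\begin{enumerate}
\item The map $f$ preserves a rigid meromorphic geometric structure if and only if it is
a Kummer example.
\item Every $f$-invariant distribution is integrable. Its pull-back to $Z$ is the sum of
a linear foliation of $A$ and of the tangent sheaves of some of the $Z_i$.
\item If $f$ is primitive, then it preserves a distribution of rank different from $0$
and $n$ if and only if it is a Kummer example.
\end{enumerate}
In particular, a birational map with $\lambda_1(f)>1$ of a projective irreducible
hyperk\"ahler manifold is a Kummer example as soon as it preserves a nontrivial
foliation or a rigid meromorphic geometric structure.
\end{bigthm}

We do not treat non-projective K\"ahler manifolds, and we do not settle the uniruled
case. Monomial maps show that Theorem~\ref{thmC} fails there as stated. On the other
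hand, Theorems~\ref{thmA} and~\ref{thmB} apply, after a cyclic cover, to every
cohomologically hyperbolic birational map that preserves a rational pluricanonical form
of finite volume; see Section~\ref{examples}.

\section{Hyperbolic birational maps and Bochner principle}

\subsection{Positivity of divisor classes}

Varieties are irreducible and defined over $\C$, and subsheaves are coherent and
algebraic. Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$, and
let $N^1(X)$ be its real N\'eron--Severi space. We write $\xi\le\xi'$ if $\xi'-\xi$ is
pseudoeffective. A class is \emph{movable} if it lies in the closed cone generated by
the linear systems without fixed component. A \emph{pseudo-automorphism} of $X$ is a
birational self-map which is an isomorphism in codimension one. It acts linearly on
$N^1(X)$ and preserves the movable and pseudoeffective cones.

We use the following known facts.

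\begin{enumerate}
\item[(P1)] Let $\pi:W\to X$ be a birational morphism, with $W$ smooth and projective,
and let $Q$ be a nef class on $W$. Then $\pi_*Q$ is movable, and $Q\le\pi^*\pi_*Q$ by
the negativity lemma \cite[Lemma~3.39]{KM}. Conversely, by resolving base loci, every
class in the interior of the movable cone is of the form $\pi_*Q$.

\item[(P2)] Intersection numbers of nef classes are monotone with respect to $\le$. For
nef classes $B,B_1,B_2$, the reverse Khovanskii--Teissier inequality \cite{LX,JL} reads
$$(B^n)\,(B_1^p\cdot B_2^{n-p})\,\le\,\binom np\,(B_1^p\cdot B^{n-p})\,
(B^p\cdot B_2^{n-p}).$$

\item[(P3)] A pseudoeffective class has a divisorial Zariski decomposition
$\xi=P(\xi)+[N(\xi)]$, with $P(\xi)$ movable and $N(\xi)$ an effective $\R$-divisor
\cite{Na,Bou}. It is defined by asymptotic orders of vanishing along prime divisors, so
it commutes with pseudo-automorphisms.

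\item[(P4)] Let $(X,\Delta)$ be a klt pair with rational boundary such that
$K_X+\Delta$ is pseudoeffective and $P(K_X+\Delta)=0$. Then some $(K_X+\Delta)$-minimal
model program ends with a $\Q$-factorial pair $(X',\Delta')$ satisfying
$K_{X'}+\Delta'\sim_\Q0$; see \cite{Dr1,Go} and \cite[Corollary~V.4.9]{Na}.
\end{enumerate}

\subsection{Numerically hyperbolic maps}

Let $f$ be a birational self-map of $X$ and $H$ an ample class on $X$. Given $N\ge1$,
an \emph{$N$-model} is a birational morphism $\pi_0:W\to X$, with $W$ smooth and
projective, such that $\pi_k:=f^k\circ\pi_0$ is a morphism for $k=\pm N$. We set
$H_k:=\pi_k^*H$ and
$$\deg_p(f^N):=H_N^p\cdot H_0^{n-p},\qquad
\lambda_p(f):=\lim_{N\to\infty}\deg_p(f^N)^{1/N}.$$
These limits, the \emph{dynamical degrees}, exist and are birational invariants
\cite{DS,Da}.

\begin{defi}\label{def-hyp}
Let $\ep_N$ be the supremum of $Q\cdot H_0^{n-1}$ over all $N$-models and all nef
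classes $Q$ on them such that
$$Q\le H_N\quad\text{and}\quad Q\le H_{-N}.$$
We say that $f$ is \emph{numerically hyperbolic} if $\ep_N\to0$ as $N\to\infty$.
\end{defi}

If $H'$ is an ample class on another birational model of $X$, then $C^{-1}H\le H'\le CH$
on a common resolution, for some $C>0$. These inequalities persist after pull-back by
$f^{\pm N}$. By (P2), replacing $H$ with $H'$ changes $\ep_N$ by a bounded factor. So
numerical hyperbolicity is invariant under birational conjugacy.

A cohomologically hyperbolic map has no rational first integral, by the product formula
of Dinh and Nguy\^en \cite{DN}. The following proposition is a numerical counterpart of
that fact. Inequalities of type (P2) were used to study degree growth in \cite{Da,Xie}.

\begin{prop}\label{cohom}
A cohomologically hyperbolic birational map is numerically hyperbolic.
\end{prop}

\begin{proof}
Let $\lambda_p$ be the largest dynamical degree. Choose $\tau>1$ such that
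$\tau^{|q-p|}\lambda_q\le\lambda_p$ for all $q$. Let $Q$ be as in
Definition~\ref{def-hyp}, and put $t:=\tau^N$ and $B:=H_0+tQ$. The class $B$ is nef and
$B^n\ge t\,Q\cdot H_0^{n-1}$. From $B\le H_0+tH_N$ we get
$$H_N^p\cdot B^{n-p}\,\le\,\sum_{m=0}^{n-p}\binom{n-p}{m}t^m\deg_{p+m}(f^N)
\,\le\,\lambda_p^{N}e^{o(N)}.$$
In the same way, $B\le H_0+tH_{-N}$ gives
$$B^p\cdot H_{-N}^{n-p}\,\le\,\sum_{m=0}^{p}\binom{p}{m}t^m\deg_{p-m}(f^N)
\,\le\,\lambda_p^{N}e^{o(N)}.$$
Both bounds are independent of $Q$. Moreover
$H_N^p\cdot H_{-N}^{n-p}=\deg_p(f^{2N})=\lambda_p^{2N}e^{o(N)}$. Applying (P2) with
$B_1=H_N$ and $B_2=H_{-N}$, we obtain $B^n\le e^{o(N)}$. Hence
$\ep_N\le\tau^{-N}e^{o(N)}$.
\end{proof}

\begin{prop}\label{movable}
Let $f$ be a birational self-map of $X$.
\begin{enumerate}
\item Suppose that $f$ is a pseudo-automorphism. Then $f$ is numerically hyperbolic if
and only if it fixes no nonzero movable class.
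\item Suppose that $X$ is smooth, $K_X$ is pseudoeffective and $f$ is numerically
hyperbolic. Then $P(K_X)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $f$ is numerically hyperbolic. In case (1), let $P$ be an invariant movable
class and put $\xi:=P$. In case (2), put $P:=P(K_X)$ and $\xi:=K_X$. We must show that
$P=0$. Fix $C>0$ such that $CH-\xi$ is ample.

Let $N\ge1$ and $\delta>0$. By (P1), there is a nef class $Q$ on an $N$-model $W$ with
$\pi_{0*}Q=P+\delta H$. We claim that
\begin{equation}\label{push}
\pi_{k*}Q\,\le\,\xi+\delta\,\pi_{k*}H_0\qquad(k=\pm N).
\end{equation}
In case (1) this is an equality, because $\pi_{k*}=f^k_*\pi_{0*}$. In case (2), we have
$$Q\,\le\,\pi_0^*(K_X+\delta H)\,\le\, K_W+\delta H_0$$
by (P1), and \eqref{push} follows from $\pi_{k*}K_W=K_X$.

The class $\pi_{k*}H_0$ does not depend on $W$. So if $\delta$ is small enough in terms
of $N$, then $\pi_{k*}Q\le CH$, and (P1) gives $Q\le CH_k$ for $k=\pm N$. Therefore
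$$C\ep_N\,\ge\, Q\cdot H_0^{n-1}\,\ge\, P\cdot H^{n-1}$$
for every $N$. It follows that $P\cdot H^{n-1}=0$, and so $P=0$.

It remains to prove the converse in (1). Let $f$ be a pseudo-automorphism such that
$\ep_N$ does not tend to $0$. After scaling down, we find $c>0$ and, for infinitely many
$N$, a class $Q_N$ as in Definition~\ref{def-hyp} with $Q_N\cdot H_0^{n-1}=c$. The
movable classes $P_N:=\pi_{0*}Q_N$ have a limit point $P\ne0$. The classes
$f_*^{\pm N}P_N$ are pseudoeffective and $\le H$, so they are bounded. Hence $P$ lies in
the sum $E$ of the generalized eigenspaces of $f_*$ for the eigenvalues of modulus one.
The movable classes in $E$ thus form a nonzero invariant closed convex cone containing
no line. By the Perron--Frobenius theorem, this cone contains an eigenvector. Its
eigenvalue is positive and of modulus one, so the eigenvector is fixed.
\end{proof}

\begin{coro}\label{hk}
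A birational self-map $f$ of a projective irreducible hyperk\"ahler manifold with
$\lambda_1(f)>1$ is numerically hyperbolic.
\end{coro}

\begin{proof}
The map $f$ is a pseudo-automorphism. It acts on $N^1(X)$ with spectral radius
$\lambda_1(f)$, and it preserves the Beauville--Bogomolov form $q$, which is Lorentzian
on $N^1(X)$. A fixed class $\xi\neq0$ is orthogonal to the two isotropic eigenvectors
for $\lambda_1(f)^{\pm1}$, so $q(\xi)<0$. Since $q\ge0$ on the movable cone
\cite[\S4]{Bou}, Proposition~\ref{movable}(1) applies.
\end{proof}

\subsection{A model without invariant classes}

\begin{prop}\label{model}
Let $f$ be a numerically hyperbolic birational self-map of a non-uniruled projective
manifold $X$. Then $X$ is birational to a $\Q$-factorial projective variety $Y$ with
canonical singularities and $K_Y\sim_\Q0$, on which $f$ is a pseudo-automorphism and no
iterate of $f$ fixes a nonzero pseudoeffective class.
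\end{prop}

\begin{proof}
The class $K_X$ is pseudoeffective by \cite{BDPP}. By Proposition~\ref{movable}(2) and
(P4), $X$ has a $\Q$-factorial terminal model with torsion canonical divisor. On this
model $f$ is a pseudo-automorphism \cite[Corollary~3.54]{KM}. Among all $\Q$-factorial
projective models with canonical singularities and torsion canonical divisor on which
$f$ is a pseudo-automorphism, let $Y$ have the smallest Picard number.

Suppose that an iterate of $f$ fixes a nonzero pseudoeffective class on $Y$. Summing over
its orbit gives such a class $\xi$ fixed by $f$. By (P3) and
Proposition~\ref{movable}(1), we have $P(\xi)=0$. So the reduced divisor
$D:=\mathrm{Supp}\,N(\xi)$ is nonzero and $f$-invariant. For the same reason $P(D)=0$.

Apply (P4) to the klt pair $(Y,\delta D)$, with $\delta>0$ small and rational. We get a
birational contraction $Y\dashrightarrow Y'$ with $K_{Y'}+\delta D'\sim_\Q0$. A
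pluricanonical form trivializing $mK_Y$ also trivializes $mK_{Y'}$. Hence $D'=0$, and
$Y'$ has the same discrepancies as $Y$, so it is canonical.

Every divisor contracted by the program is covered by curves that are negative on the
strict transform of $D$. Thus the contracted divisors are exactly the components of
$D$. As $f$ permutes these components, it permutes the remaining prime divisors of $Y$.
So $f$ is a pseudo-automorphism of $Y'$. But $Y'$ has smaller Picard number than $Y$, a
contradiction.
\end{proof}

\subsection{Singular Ricci-flat metrics}\label{RF}

Let $Z$ be a projective variety of dimension $n$ with canonical singularities and
$K_Z\sim_\Q0$, and let $\alpha$ be an ample class. By \cite{EGZ}, the class $\alpha$
contains a unique positive current with bounded potentials which restricts to a
Ricci-flat K\"ahler metric $\om$ on $Z_\reg$. Fix a projective log resolution
$\nu:W\to Z$ which is an isomorphism over $Z_\reg$. The class $\nu^*\alpha$ is nef and
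big, and
$$K_W\equiv\sum a_iE_i,\qquad a_i\ge0,\qquad E_i\cdot(\nu^*\alpha)^{n-1}=0,$$
where the $E_i$ are the exceptional divisors. The next lemma summarizes the
approximation used in \cite{Gue} and \cite[\S\S2.3--2.4]{BDG}.

\begin{lemm}\label{approx}
There are K\"ahler metrics $\om_j$ on $W$ such that $[\om_j]\to\nu^*\alpha$,
$\om_j\to\om$ in $\mathcal C^\infty_{\rm loc}(Z_\reg)$, and
$\int_W|\Ric\om_j|_{\om_j}\,\om_j^n\to0$.
\end{lemm}

\begin{proof}
Fix a K\"ahler form $\om_W$, sections $s_i$ defining the $E_i$, and hermitian metrics on
$\mathcal O(E_i)$ with first Chern forms $\Theta_i$. With
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$, put
$$\theta_{i,\ep}:=\Theta_i+dd^c\log(|s_i|^2+\ep^2),\qquad
\chi_{i,\ep}:=\frac{\ep^2}{|s_i|^2+\ep^2}.$$
By Yau's theorem, there is a K\"ahler metric $\om_{t,\ep}$ in
$\alpha_t:=\nu^*\alpha+t[\om_W]$ with Ricci form $-2\pi\sum a_i\theta_{i,\ep}$. We quote
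two facts. First, $\om_{t,\ep}\to\om$ in $\mathcal C^\infty_{\rm loc}(Z_\reg)$ as
$t,\ep\to0$ \cite{EGZ,BEGZ}. Second, for fixed $t$, the integral
$\int_W\chi_{i,\ep}\,\om_W\wedge\om_{t,\ep}^{n-1}$ tends to $0$ with $\ep$
\cite[Lemma~3.7]{Gue}.

A direct computation gives
$\theta_{i,\ep}\ge\chi_{i,\ep}\Theta_i\ge-C\chi_{i,\ep}\,\om_W$. Since the norm of a
semipositive form is at most its trace,
$$\int_W|\theta_{i,\ep}|_{\om_{t,\ep}}\,\om_{t,\ep}^n\,\le\,
n\,E_i\cdot\alpha_t^{n-1}+2nC\int_W\chi_{i,\ep}\,\om_W\wedge\om_{t,\ep}^{n-1}.$$
The first term tends to $0$ with $t$. It suffices to take $t_j\to0$ and then $\ep_j$
small enough.
\end{proof}

A finite surjective morphism between normal varieties is \emph{quasi-\'etale} if it is
\'etale in codimension one. We need the singular Beauville--Bogomolov decomposition in
the following form.

\begin{thm}[{\cite{Dr2,GGK,HP}}]\label{BB}
Let $Y$ be a projective variety with canonical singularities and $K_Y\sim_\Q0$. There is
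a quasi-\'etale cover $\gamma:Z=A\times Z_1\times\cdots\times Z_r\to Y$, where $A$ is an
abelian variety and each $Z_i$ is an irreducible Calabi--Yau or irreducible symplectic
variety of dimension $n_i\ge2$.

Each $Z_i$ has canonical singularities and trivial canonical divisor, and it is not a
quasi-\'etale quotient of an abelian variety. Its singular Ricci-flat metrics have
holonomy $\mathrm{SU}(n_i)$ or $\mathrm{Sp}(n_i/2)$, respectively. On $Z_\reg$ and on
each $(Z_i)_\reg$, all holomorphic tensors are parallel for the singular Ricci-flat
metrics.
\end{thm}

\begin{set}\label{set}
Let $(X,f)$ and $Y$ be as in Proposition~\ref{model}, and let $\gamma:Z\to Y$ be as in
Theorem~\ref{BB}. We denote by $\sigma_i$ the volume form or the symplectic form of
$Z_i$, and we put $n_0:=\dim A$. We fix an ample class $H$ on $Y$, and we let $\om$ be
the singular Ricci-flat metric in $\alpha:=\gamma^*H$. We write
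$T_{Z_\reg}=T_0\oplus\cdots\oplus T_r$ for the splitting given by the factors.
\end{set}

By uniqueness, $\om$ is the pull-back of the singular Ricci-flat metric in $H$. The $Z_i$
have irregularity zero, so $\alpha$ is a sum of ample classes pulled back from the
factors. By uniqueness again, $\om$ is a product metric. Its holonomy group acts
trivially on $T_0$, while $T_1,\ldots,T_r$ give nontrivial irreducible representations
that are pairwise non-isomorphic.

\begin{prop}\label{cover}
In Setting~\ref{set}, an iterate of $f$ lifts to a pseudo-automorphism
$g=g_0\times\cdots\times g_r$ of $Z$, where $g_0$ is an affine automorphism and
$g_i^*\sigma_i=\sigma_i$ for $i\ge1$. No nonzero effective divisor on $Z$ is
$g$-invariant, and every $g$-invariant rational function is constant.
\end{prop}

\begin{proof}
By purity of the branch locus, $\gamma$ corresponds to a subgroup of finite index in the
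finitely generated group $\pi_1(Y_\reg)$. The pseudo-automorphism $f$ induces an outer
automorphism of this group, and there are finitely many subgroups of a given index. So an
iterate of $f$ lifts to a pseudo-automorphism $g$ of $Z$.

The holomorphic endomorphisms of $T_{Z_\reg}$ are parallel. They therefore form the
algebra $\mathrm{End}(\Lie\,A)\times\C^r$. By Hartogs' theorem, $g$ acts on this algebra,
and it permutes the minimal central idempotents. After passing to an iterate, $g$
preserves each $T_i$. It is then a product of birational maps $g_i$.

A birational self-map of $A$ is an affine automorphism. For $i\ge1$, the form
$g_i^*\sigma_i$ is holomorphic on $(Z_i)_\reg$, hence parallel, hence a constant multiple
of $\sigma_i$. The constant is a root of unity, by finiteness of the pluricanonical
representations of a resolution of $Z_i$ \cite[Theorem~14.10]{Ue}. A further iterate
preserves all the $\sigma_i$.

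If $D\ne0$ were an invariant effective divisor, then $\gamma_*D$ would give a nonzero
pseudoeffective class on $Y$ fixed by an iterate of $f$. This is excluded by
Proposition~\ref{model}. In particular, an invariant rational function has no poles.
\end{proof}

From now on, $g$ is part of Setting~\ref{set}.

\subsection{Flatness of invariant subsheaves}

By a \emph{tensor bundle} we mean a finite direct sum of bundles of the form
$T^{\otimes a}\otimes (T^*)^{\otimes b}$. A rank one subsheaf $M$ of a tensor bundle on
$Z_\reg$ determines a Weil divisor class on $Z$, so it has a degree
$M\cdot\alpha^{n-1}$.

The following form of the Bochner principle is in substance contained in \cite{Gue,GGK}.
We give the short proof, which follows that of \cite[Theorem~A]{BDG}.

\begin{thm}\label{bochner}
Let $(Z,\alpha,\om)$ be as at the beginning of Section~\ref{RF}. Let $M$ be a saturated
rank one subsheaf of a tensor bundle $\cE$ on $Z_\reg$. If $M\cdot\alpha^{n-1}=0$, then
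$M$ is a parallel subbundle.
\end{thm}

\begin{proof}
Let $\cE_W$ be the corresponding tensor bundle on $W$. The sheaf $M$ extends to a
saturated rank one subsheaf of $\cE_W$, which is a line bundle $L^{-1}$. We thus have a
nonzero section $s\in H^0(W,\cE_W\otimes L)$, and $c_1(L)\cdot(\nu^*\alpha)^{n-1}=0$.

Fix a smooth hermitian metric on $L$, with curvature form $\rho\in2\pi c_1(L)$. Give
$\cE_W$ the metric induced by the K\"ahler metric $\om_j$ of Lemma~\ref{approx}. The mean
curvature of $\cE_W\otimes L$ is $K=K_j+(\mathrm{tr}_{\om_j}\rho)\,\mathrm{Id}$, where
$|K_j|\le C|\Ric\om_j|$ and $C$ depends only on $n$ and on the type of $\cE$. Write
$\Delta=\mathrm{tr}_{\om_j}\sqrt{-1}\,\partial\overline\partial$. For $\delta>0$ we have
$$\Delta\log(\delta+|s|^2)\,=\,\frac1{\delta+|s|^2}\left(|D's|^2-
\frac{|\langle D's,s\rangle|^2}{\delta+|s|^2}-\langle Ks,s\rangle\right).$$
Where $s\ne0$, the first two terms in the bracket add up to at least $|(D's)^\perp|^2$,
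where $\perp$ denotes the component orthogonal to $s$. We integrate over $W$ and let
$\delta$ go to $0$. Monotone and dominated convergence give
$$\int_W\frac{|(D's)^\perp|^2}{|s|^2}\,\om_j^n\,\le\,
C\int_W|\Ric\om_j|\,\om_j^n+2\pi n\,c_1(L)\cdot[\om_j]^{n-1}.$$

The right-hand side tends to $0$ as $j\to\infty$. Since $\om_j\to\om$ smoothly on compact
subsets of $Z_\reg$, we get $(D's)^\perp=0$ for the metric $\om$. So $M$ is parallel on
the Zariski open set $U=Z_\reg\cap\{s\neq0\}$. Every loop of $Z_\reg$ based in $U$ can be
approximated by loops in $U$. Hence $M|_U$ extends to a parallel subbundle on $Z_\reg$,
and this subbundle equals $M$ because $M$ is saturated.
\end{proof}

\begin{coro}\label{parallel}
In Setting~\ref{set}, every $g$-invariant saturated subsheaf of a tensor bundle on
$Z_\reg$ is a parallel subbundle.
\end{coro}

\begin{proof}
Passing to the determinant, we may assume that the subsheaf $M$ has rank one. Since $K_Z$
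is trivial, $T^*\simeq\bigwedge^{n-1}T$ on $Z_\reg$. So there is a nonzero morphism
$M\to T^{\otimes m}$ for some $m\ge0$. Let $M'\subset T_W^{\otimes m}$ be the saturation
of its image on the resolution $W$. We have $-M\sim-\nu_*M'+D$ with $D$ effective.

The class $K_W$ is pseudoeffective. By a theorem of Campana and P\u aun
\cite[Theorem~1.2]{CP}, every torsion-free quotient of $(T_W^*)^{\otimes m}$ then has
pseudoeffective determinant. So $-M'$ is pseudoeffective, and so is the class
$-\gamma_*M\in N^1(Y)$.

This class is fixed by an iterate of $f$, hence it is zero by Proposition~\ref{model}.
Therefore $M\cdot\alpha^{n-1}=\gamma_*M\cdot H^{n-1}=0$, and Theorem~\ref{bochner}
applies.
\end{proof}

This completes the proof of Theorem~\ref{thmA}.

\section{Geometric structures preserved by a hyperbolic map}

\subsection{Meromorphic geometric structures}

We follow the formalism of \cite{DG}. For a smooth variety $U$ of dimension $n$, let
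$R^k(U)$ be the variety of $k$-jets at $0$ of local biholomorphisms $(\C^n,0)\to U$. It
is a principal bundle over $U$ under the algebraic group $D^k$ of $k$-jets of
automorphisms of $(\C^n,0)$. Every local biholomorphism $\psi$ of $U$ lifts to a map
$R^k\psi$.

\begin{defi}
A \emph{meromorphic geometric structure} of order $k$ on a projective variety is a
$D^k$-equivariant morphism $\phi:R^k(U)\to V$, where $U$ is a smooth dense Zariski open
subset and $V$ is a variety with an algebraic action of $D^k$.

A map $\psi$ \emph{preserves} $\phi$ if $\phi\circ R^k\psi=\phi$ wherever both sides are
defined. The structure is \emph{rigid} if, for some $l$, the germs of biholomorphisms
preserving $\phi$ at a general point are determined by their $l$-jets.
\end{defi}

We do not assume that $V$ is affine. Thus distributions, webs and projective connections
are included, as well as rational tensors and affine connections. A structure that is
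rigid in Gromov's sense on a Zariski open set is rigid in the above sense. Structures
can be pulled back by dominant generically finite rational maps.

The \emph{Galois groupoid} of a birational map $g$ is described, over a general point,
by the local biholomorphisms that preserve all $g$-invariant rational functions on all
the bundles $R^k$; see \cite{Ma,Cas}. For each $k$, these functions form a finitely
generated $D^k$-stable field. By Weil's regularization theorem, this field defines a
meromorphic geometric structure preserved by $g$. So describing all the invariant
structures determines the Galois groupoid.

\subsection{The Galois groupoid}

The Bochner principle controls structures of order one. To reach higher orders, we use
the algebra underlying Cartan's classification of pseudogroups, which plays the same role
in \cite{CL}. We also need the following lemma.

\begin{lemm}\label{noconn}
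The tangent bundle of $(Z_i)_\reg$ has no holomorphic connection.
\end{lemm}

\begin{proof}
Outside a closed subset of codimension at least three, $Z_i$ has quotient singularities
\cite[Proposition~9.3]{GKKP}. By Hartogs' theorem in the local uniformizing charts, a
holomorphic connection would extend to the orbifold tangent bundle over this locus.

A general complete intersection surface $\Sigma\subset Z_i$ is a compact orbifold
contained in this locus. The curvature of the connection has type $(2,0)$, so its second
Chern form vanishes on $\Sigma$. Hence the orbifold Chern number
$\widehat c_2(Z_i)\cdot H_i^{n_i-2}$ is zero, for $H_i$ ample. As $K_{Z_i}\equiv0$, the
theorem of Lu and Taji \cite{LT} shows that $Z_i$ is a quasi-\'etale quotient of an
abelian variety. This contradicts Theorem~\ref{BB}.
\end{proof}

\begin{thm}\label{galois}
In Setting~\ref{set}, a meromorphic geometric structure $\phi$ on $Z$ is preserved by $g$
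if and only if it is preserved by $\cG$. In that case, $\phi$ extends holomorphically to
$Z_\reg$.
\end{thm}

\begin{proof}
At a general point, the germ of $g$ belongs to $\cG$. This gives one implication. For the
other, let $\phi:R^k(U)\to V$ be preserved by $g$. We may assume that $k\ge2$.

\smallskip
\emph{Step 1: adapted frames.} Write $\C^n=\C^{n_0}\times\cdots\times\C^{n_r}$. For
$i\ge1$, give $\C^{n_i}$ its standard volume form or symplectic form, according to the
type of $Z_i$. Let $S_i=\mathrm{SL}(n_i,\C)$ or $\mathrm{Sp}(n_i,\C)$ be the linear group
preserving this form. Let $S_i^k$ be the algebraic group of $k$-jets of automorphisms of
$(\C^{n_i},0)$ preserving it. The group $S_i^k$ is connected, being the semidirect
product of $S_i$ and a unipotent group. Set $S=\prod S_i$ and $S^k=\prod S_i^k$.

We have $\Lie\,S_i^k=\fg_{i,1}\oplus\cdots\oplus\fg_{i,k}$, where $\fg_{i,j}$ is the
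space of divergence-free, respectively Hamiltonian, vector fields with homogeneous
coefficients of degree $j$. As an $S_i$-module, $\fg_{i,j}$ is the trace-free part of
$\mathrm{Sym}^j(\C^{n_i})^*\otimes\C^{n_i}$, respectively
$\mathrm{Sym}^{j+1}(\C^{n_i})^*$. So the $\fg_{i,j}$ are nontrivial, irreducible and
pairwise non-isomorphic $S$-modules. Moreover,
\begin{equation}\label{bracket}
[\fg_{i,2},\fg_{i,j}]=\fg_{i,j+1}\qquad(1\le j<k).
\end{equation}
Indeed, the left-hand side is a submodule containing
$[y^2\partial_x,x^j\partial_y]\neq0$. Here $x,y$ are two coordinates, chosen to be
conjugate in the symplectic case.

Let $P^k\subset R^k(Z_\reg)$ consist of the jets of product charts
$\psi_0\times\cdots\times\psi_r$ such that $\psi_0$ is affine and $\psi_i^*\sigma_i$ is
the standard form for $i\ge1$. This is an algebraic principal subbundle with group
$$G=\GL(n_0,\C)\times S^k,$$
and it is preserved by $g$ and by $\cG$. The map
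$$\ell:P^k\to\mathrm{Isom}(\C^{n_0},\Lie\,A),\qquad \ell=d\psi_0,$$
trivializes the bundle $P^k/S^k$. The subbundles $T_i$, the forms $\sigma_i$ and the
translation invariant vector fields of $A$ are parallel. So parallel transport for $\om$
preserves $P^1$ and the function $\ell$ on it.

By equivariance, $\phi$ is determined by its restriction to $P^k$. The closure of
$\phi(P^k|_U)$ is an irreducible $G$-variety. A $G$-invariant rational function on it
pulls back to a $g$-invariant rational function on $Z$, which is constant by
Proposition~\ref{cover}. By Rosenlicht's theorem, this variety has a dense orbit. After
shrinking $U$, we may assume that $\phi$ maps $P^k|_U$ into this orbit.

Choose a point $o$ of the orbit, and let $J\subset G$ be its stabilizer. Then
$\mathcal Q:=P^k\cap\phi^{-1}(o)$ is a $g$-invariant algebraic principal $J$-subbundle
over $U$. Changing $o$ replaces $J$ by a conjugate.

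\smallskip
\emph{Step 2: order one.} Let $J_1\subset\GL(n,\C)$ and $\mathcal Q_1\subset P^1$ be the
images of $J$ and $\mathcal Q$. By Chevalley's theorem, $J_1$ is the stabilizer of a line
$l_0$ in a finite direct sum of tensor representations of $\GL(n,\C)$. The frames in
$\mathcal Q_1$ send $l_0$ to a $g$-invariant line subbundle $M$ of a tensor bundle on
$U$, and $\mathcal Q_1$ is exactly the set of frames that send $l_0$ to $M$.

By Corollary~\ref{parallel}, $M$ is parallel. Hence $\mathcal Q_1$ is stable under
parallel transport, and $J_1$ contains the holonomy group of $Z_\reg$, read in a frame of
$\mathcal Q_1$. This holonomy group is a maximal compact subgroup of $S$, so it is
Zariski dense in $S$. Therefore $S\subset J_1$.

A Levi subgroup of $J\cap S^k$ is then a Levi subgroup of $S^k$, and so it is conjugate
to $S$. Changing $o$, we may assume that $S\subset J$. It follows that $\Lie\,J$ is an
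$S$-submodule of $\Lie\,G$. By Step 1, it is the direct sum of a subspace of
$\mathfrak{gl}(n_0,\C)$ and of some of the $\fg_{i,j}$.

\smallskip
\emph{Step 3: higher order.} We claim that $\fg_{i,2}\subset\Lie\,J$ for every $i\ge1$.
Suppose that this fails for some $i$. The image of $J$ in $S_i^2=S_i\ltimes\fg_{i,2}$
then contains $S_i$ and meets the vector group $\fg_{i,2}$ in a finite, hence trivial,
subgroup. So this image is the linear group $S_i$.

Consequently, $\mathcal Q$ assigns to each $z=(z_0,\ldots,z_r)\in U$ a $2$-jet of chart
of $Z_i$ at $z_i$, well defined up to a linear change of coordinates. This is the same as
the value at $z_i$ of a torsion-free connection. Such values form the affine bundle
$$\mathcal C_i=R^2\big((Z_i)_\reg\big)/\GL(n_i,\C).$$
We have thus obtained a $g$-invariant rational section of the pull-back of
$\mathcal C_i$ to $Z_\reg$.

The polar divisor of this section is $g$-invariant, so it is zero by
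Proposition~\ref{cover}. The section is therefore regular on $Z_\reg$. Fixing all the
coordinates other than $z_i$, we get a holomorphic connection on $(Z_i)_\reg$. This
contradicts Lemma~\ref{noconn}, and the claim is proved.

By \eqref{bracket}, $\Lie\,J$ contains all the $\fg_{i,j}$. Hence $J=J_0\times S^k$ for
some subgroup $J_0$ of $\GL(n_0,\C)$.

\smallskip
\emph{Step 4: the abelian factor.} For $z\in U$, the set $\ell(\mathcal Q_z)$ is a single
$J_0$-orbit. It does not depend on $z$, because $\mathcal Q_1$ and $\ell$ are invariant
under parallel transport and $U$ is connected. Therefore
$$\phi|_{P^k}=\Phi\circ\ell$$
for a morphism $\Phi:\mathrm{Isom}(\C^{n_0},\Lie\,A)\to V$. This formula extends $\phi$
over the whole of $Z_\reg$.

The invariance of $\phi$ under $g$ means that $\Phi(dg_0\circ u)=\Phi(u)$ for all $u$.
The same identity then holds for every element of the Zariski closure of the group
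generated by $dg_0$. Hence $\cG$ preserves $\phi$.
\end{proof}

\subsection{Examples}\label{examples}

\emph{Maps without invariant classes.} Let $X$ be a simply connected projective manifold
with holonomy $\mathrm{SU}(n)$ or $\mathrm{Sp}(n/2)$. Let $f$ be a birational self-map
such that $1$ is not an eigenvalue of $f_*$ on $N^1(X)$. Such maps exist, for instance,
on Calabi--Yau threefolds of Picard number two whose automorphism group is finite
\cite{Og}. By Proposition~\ref{movable}(1), $f$ is numerically hyperbolic, and we may
take $Z=Y=X$. So every $f$-invariant meromorphic structure is preserved by all the local
biholomorphisms that preserve the volume form, respectively the symplectic form.

\emph{The role of the cover.} Let $h$ be an automorphism of positive entropy of a
projective K3 surface $\Sigma$. The map $h\times\cdots\times h$ preserves the $m$ factor
foliations of $\Sigma^m$. On the Hilbert scheme $\Sigma^{[m]}$, these descend to an
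invariant web whose branches are permuted by monodromy. So the cover $Z$ may be reducible
even when $X$ is an irreducible hyperk\"ahler manifold and $f$ is not a Kummer example.

\emph{Uniruled varieties.} The monomial map $(x,y)\mapsto(x^2y,xy)$ of $\mathbb P^2$ is
cohomologically hyperbolic. It preserves two foliations and a flat connection, but it is
not a Kummer example; see \cite{CF}.

Suppose, however, that a cohomologically hyperbolic birational map $f$ of an arbitrary
projective manifold $X$ preserves a nonzero rational section $\eta$ of $mK_X$ with
$\int_X|\eta|^{2/m}<\infty$. Let $\widehat X$ be a smooth model of a component of the
cyclic cover defined by $\eta^{1/m}$. The form $\eta^{1/m}$ is square integrable on
$\widehat X$, hence holomorphic, so $\widehat X$ is not uniruled. The map $f$ lifts to
$\widehat X$ with the same dynamical degrees \cite{DN}. Theorems~\ref{thmA}
and~\ref{thmB} therefore describe the pull-backs to $\widehat X$ of all the $f$-invariant
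structures.

\subsection{Rigid structures and foliations}

A \emph{distribution} is a saturated subsheaf of the tangent sheaf. It is
\emph{nontrivial} if its rank is different from $0$ and $n$.

\begin{thm}\label{kummer}
In Setting~\ref{set}, the following hold.
\begin{enumerate}
\item The conditions ``$f$ preserves a rigid meromorphic geometric structure'',
``$r=0$'' and ``$f$ is a Kummer example'' are equivalent.
\item The pull-back to $Z_\reg$ of an $f$-invariant distribution is of the form
$\cF_0\oplus\bigoplus_{i\in I}T_i$, where $I\subset\{1,\ldots,r\}$ and $\cF_0\subset T_0$
is defined by a linear subspace of $\Lie\,A$.
\item If $f$ is primitive, then it preserves a nontrivial distribution if and only if it
is a Kummer example.
\end{enumerate}
\end{thm}

\begin{proof}
(1): Let $\phi$ be an invariant structure, and suppose that $r\ge1$. Near a general point
of $Z$, choose centered product coordinates in which $\sigma_1$ is standard. Let $x,y$ be
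two coordinates on $Z_1$, conjugate in the symplectic case. For $l\ge1$, consider the map
that replaces $y$ by $y+x^{l+1}$ and fixes the other coordinates. It belongs to $\cG$ and
has the same $l$-jet as the identity. By Theorem~\ref{galois}, it preserves the pull-back
of $\phi$. So $\phi$ is not rigid.

Now suppose that $r=0$. The Galois closure of $A\to Y$ is \'etale over $A$, so it is an
abelian variety. Dividing it by the translations in the Galois group, we write $Y=A'/F$,
where $A'$ is abelian and $F$ acts freely in codimension one and contains no nontrivial
translation. The group $\pi_1(Y_\reg)$ is an extension of $F$ by the lattice $\pi_1(A')$.
This lattice is the set of elements with finitely many conjugates, so it is a
characteristic subgroup. Hence $f$ itself lifts to a birational self-map of $A'$, which
is an affine automorphism. Thus $f$ is a Kummer example.

Finally, a Kummer example preserves the meromorphic connection induced by the flat
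connection of the abelian variety, and this structure is rigid.

(2): By Corollary~\ref{parallel}, the pull-back is a parallel subbundle. The statement
follows from the description of the holonomy given after Setting~\ref{set}.

(3): Let $\cF$ be a nontrivial invariant distribution, and suppose that $r\ge1$. If
$n_0=0$, then $\cF$ has algebraic leaves by (2). If $n_0>0$, consider instead
$T_1\oplus\cdots\oplus T_r$. It is the orthogonal complement of the fixed space of the
local holonomy group, so it descends to a nontrivial foliation of $Y_\reg$. This
foliation has algebraic leaves and is invariant under an iterate of $f$. In both cases,
an iterate of $f$ preserves a rational fibration over a base of dimension different from
$0$ and $n$. This contradicts primitivity. So $r=0$, and $f$ is a Kummer example by (1).

Conversely, let $f$ be induced on $A'/F$ by an affine automorphism $h$. By the
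Perron--Frobenius theorem, $f$ has a nef eigenclass on $A'/F$, and its eigenvalue is not
$1$ by Proposition~\ref{movable}(1). So $dh$ has an eigenvalue of modulus different from
one. Since $|\det dh|=1$, the stable subspace of $dh$ is nonzero and proper. It is
$F$-invariant, because an iterate of $h$ commutes with $F$. It therefore defines a
nontrivial $f$-invariant foliation.
\end{proof}

The last assertion of Theorem~\ref{thmC} follows. Indeed, a birational map with
$\lambda_1(f)>1$ of a projective irreducible hyperk\"ahler manifold is numerically
hyperbolic by Corollary~\ref{hk}, and it is primitive by \cite{LB1}.

\end{document}
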